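\documentclass[11pt,a4paper]{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage[top=3cm,bottom=3cm,left=2.5cm,right=2.5cm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem*{remark*}{Remark}
\newtheorem*{remarks*}{Remarks}
\newtheorem*{example*}{Example}
\newtheorem*{definition*}{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\oo}{\mathfrak{o}}
\newcommand{\ty}{\mathfrak{t}}
\newcommand{\ff}{\mathbf{f}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\ol}{\overline}
\newcommand{\wt}{\widetilde}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sp}{Sp}
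\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\pres}{r}

\keywords{Cuspidal representations, Harish-Chandra induction, general linear groups, classical groups, finite rings}
\subjclass[2020]{Primary 20G05; Secondary 20C33, 20C15, 20C20, 20G25.}

\begin{document}

\begin{abstract}
We construct all of the irreducible representations of $\GL_n(R)$, for every finite ring $R$, and we determine which of them are cuspidal in the sense of Crisp, Meir and Onn. Each representation is induced from the unit group of a subring of $M_n(R)$, and is built from a linear character and a representation of a product of general linear groups over finite fields. The construction also applies to the unitary, symplectic and orthogonal groups over finite rings of odd order, and to modular representations in non-defining characteristic.
\end{abstract}

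\title[Representations of general linear and classical groups over finite rings]{Irreducible and cuspidal representations of general linear \\ and classical groups over finite rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Introduction}

Harish-Chandra's approach to the representations of a finite reductive group has two halves: one finds the cuspidal representations, and one decomposes the representations induced from them. Crisp, Meir and Onn \cite{CMO1} have proposed a version of this approach for groups over finite rings. In \cite{CMO2} they carried it out for the principal series of $\GL_n(R)$, where the cuspidal data are characters of the diagonal subgroup. The description of the cuspidal representations in general is the second of the two fundamental problems posed in \cite[\S1.3]{CMO3}. In this paper we construct every irreducible representation of $\GL_n(R)$, for all $n$ and all finite rings $R$, and we identify the cuspidal ones. We do the same for the classical groups over finite rings of odd order.

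Over a finite field the characters of $\GL_n$ were found by Green \cite{Green}. Over the quotients $\oo/\varpi^\ell$ of a compact discrete valuation ring, complete constructions at all levels have been given for $n=2$ (see \cite{Onn}), and for $n=3$ in residue characteristic greater than $3$ \cite{AKOV,OPS}. For general $n$ the \emph{regular} representations have been constructed \cite{Hill_Reg,KOS,SS}, and the case $\ell=2$ has been reduced to the study of centralisers in $\GL_n(\F_q)$ \cite{Singla}. Hill's Jordan decomposition \cite{Hill_Jord}, recently made explicit for even $\ell$ by Chen \cite{Chen}, reduces the general problem to the representations attached to nilpotent orbits. As Chen reports, the construction of all of these for $n\geq 4$ has been believed to be intractable.

The natural tool is Clifford theory, and there are two obstacles to applying it repeatedly: one loses control of the stabilisers, and one meets projective representations. We show that neither obstacle arises if the normal subgroups are taken to be of the form $1+K$, with $K$ a nilpotent ideal. The stabiliser of any linear character of $1+K$ is the unit group of a subring (Lemma~\ref{lem:key}), so the same step can be applied again. When no further step is possible, what remains is a Heisenberg group and a product of classical groups over finite fields, and the associated cohomology class is always trivial (Propositions~\ref{prop:heisenberg} and~\ref{prop:extension}).

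The data produced by this procedure cannot be expected to have normal forms, since the classification problem for the groups $\GL_n(\Z/p^2)$ is wild \cite{Nagornyi}, and we do not claim to give any. What one can ask for is a reduction to the similarity problem for matrices. Theorem~\ref{thm:matrices} provides this for the groups $\GL_n(\oo/\varpi^\ell)$, at all levels $\ell$, when $\oo$ has characteristic zero and the residue characteristic exceeds an explicit bound.

\subsection*{Notation and definitions.}
A finite ring is a product of rings of prime-power order, so we fix a prime $p$ and a ring $A$ with $1$, not necessarily commutative, whose order is a power of $p$. The main example is $A=M_n(R)$. We treat two cases together.
\begin{enumerate}[(1)]
\item In the \emph{linear case}, $p$ is arbitrary and $\iota$ is the identity map of $A^\times$.
\item In the \emph{classical case}, $p$ is odd, $A$ carries an involution $*$ with $(ab)^*=b^*a^*$, and $\iota(g)=(g^*)^{-1}$. In this case the words `subring' and `ideal' always refer to $*$-stable ones.
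\end{enumerate}
In both cases $G$ denotes the group of fixed points of $\iota$ in $A^\times$. Subrings contain $1$. For a subring $B$ with a nilpotent two-sided ideal $K$ we put
\[
G_B=G\cap B \qquad\text{and}\qquad N_K=G\cap(1+K).
\]
We write $J(B)$ for the Jacobson radical of $B$, and $\ol B=B/J(B)$. The quotient $G_B/N_{J(B)}$ is the group attached to $\ol B$ in the way that $G$ is attached to $A$ (Lemma~\ref{lem:coprime}). It is a product of general linear groups over finite fields in the linear case, and a product of general linear, unitary, symplectic and orthogonal groups over finite fields in the classical case.

A linear character $\theta:1+K\to\C^\times$ will be called \emph{admissible} if $\theta\circ\iota=\theta$. For such a character we set
\[
Z_B(K,\theta)=\{b\in B \mid \theta(1+by)=\theta(1+yb)\text{ for all }y\in K\}.
\]
Lemma~\ref{lem:key} shows that this is a subring containing $K$.

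\begin{definition*}
A \emph{tower} consists of sequences
\[
A=B_0\supseteq B_1\supseteq\cdots\supseteq B_r=B,\qquad 0=I_0\subseteq I_1\subseteq\cdots\subseteq I_r=I,
\]
and an admissible character $\theta$ of $1+I$, such that for $1\le i\le r$ the set $I_i$ is a nilpotent ideal of $B_{i-1}$ and $B_i=Z_{B_{i-1}}(I_i,\theta)$. We denote the tower by $\ty=(B,I,\theta)$. It is a \emph{type} if there is no nilpotent ideal $K\supsetneq I$ of $B$ such that $\theta$ extends to an admissible character of $1+K$.
\end{definition*}

Thus one obtains a type by starting from $(A,0,1)$, and alternately extending the character and shrinking the ring until this is no longer possible. Every sequence of choices leads to a type. We say that a representation of $G$ \emph{contains} $\ty$ if its restriction to $N_I$ contains $\theta$, and we write $\Irr(G,\ty)$ for the set of isomorphism classes of irreducible complex representations with this property. Two types $\ty$ and $\ty'$ \emph{intertwine} if, for some $g\in G$, the character $\theta$ agrees with the $g$-conjugate of $\theta'$ on $N_I\cap gN_{I'}g^{-1}$.

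A \emph{frame} in $A$ is a sequence $\ff=(f_1,\dots,f_k)$ of orthogonal idempotents with sum $1$, which in the classical case satisfy $f_i^*=f_{k+1-i}$. It is \emph{proper} if at least two of the $f_i$ are nonzero. A frame determines the $\iota$-stable groups
\[
\wt U=1+\sum_{i<j}f_iAf_j,\qquad \wt L=\Big(\sum_i f_iAf_i\Big)^{\times},\qquad \wt V=1+\sum_{i>j}f_iAf_j,
\]
whose intersections with $G$ we denote by $U$, $L$ and $V$. Writing $e_X=|X|^{-1}\sum_{x\in X}x$ for each subgroup $X$, the restriction functor of \cite{CMO1,CMO2} sends a representation $\pi$ of $G$ to the representation $\pres_\ff\pi=e_Ue_V\pi$ of $L$.

\begin{definition*}
An irreducible representation $\pi$ of $G$ is \emph{cuspidal} if $\pres_\ff\pi=0$ for every proper frame $\ff$ in $A$.
\end{definition*}

For $G=\GL_n(R)$ with $R$ local, every frame is conjugate to a block-diagonal one, and this is the notion of cuspidality used in \cite{CMO3}. The same definitions apply with $B$ or $\ol B$ in place of $A$.

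In the following examples $G=\GL_n(R)$ with $R=\oo/\varpi^\ell$, and $\psi$ is an additive character of $R$ that is nontrivial on $\varpi^{\ell-1}R$.

\begin{example*}
Let $\ell=2m$, and let $\beta\in A$ be a matrix whose reduction modulo $\varpi$ is cyclic. Take $I_1=\varpi^mA$ and $\theta(1+y)=\psi(\tr\beta y)$. Then $B_1=R[\beta]+I_1$, and each extension of $\theta$ to $1+J(B_1)$ gives a type with $B=B_1$. For these types Theorem~\ref{thm:construction} is Hill's construction of regular representations \cite{Hill_Reg}. By Corollary~\ref{cor:cuspidal}, the resulting representations are cuspidal exactly when the characteristic polynomial of $\beta$ modulo $\varpi$ is a power of an irreducible polynomial.
\end{example*}

\begin{example*}
Let $\ell=2$, let $I$ be the set of matrices that are strictly upper triangular modulo $\varpi$, and let
\[
\theta(1+y)=\psi\big(\varpi y_{12}+\dots+\varpi y_{n-1,n}+y_{n1}\big).
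\]
Put $I_{i+1}=J(B_i)$. For $2i\le n$ the ring $B_i$ consists of the matrices whose reduction is block upper triangular of shape $(1^i,n-2i,1^i)$, with the $2i$ outer diagonal entries all equal. The tower ends in the type $(R+I,I,\theta)$. The corresponding cuspidal representations, familiar from the theory of simple supercuspidals, are not regular when $n\ge3$.
\end{example*}

\section{Main results}

Given a type $\ty=(B,I,\theta)$ we write $J=J(B)$ and $H=H_\ty=G_B/N_J$, and we regard representations of $H$ as representations of $G_B$.

\begin{theorem}\label{thm:construction}
\begin{enumerate}[\rm(a)]
\item For each type $\ty$, the group $N_J$ has a unique irreducible representation $\eta$ whose restriction to $N_I$ contains $\theta$. It has dimension $[N_J:N_I]^{1/2}$, and it extends to a representation $\kappa$ of $G_B$.
\item For each type $\ty$, the formula
\[
\pi(\ty,\sigma)=\Ind_{G_B}^G(\kappa\otimes\sigma)
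\]
defines a bijection from $\Irr(H)$ to $\Irr(G,\ty)$.
\item Every irreducible representation of $G$ contains a type. The sets $\Irr(G,\ty)$ and $\Irr(G,\ty')$ are equal if $\ty$ and $\ty'$ intertwine, and are disjoint otherwise.
\end{enumerate}
\end{theorem}

The partition of $\Irr(G)$ in part (c) depends only on the abstract group $G$ and the prime $p$, as the next result shows. Let $\Lambda=\ol\Z[1/p]$, where $\ol\Z\subset\C$ is the ring of algebraic integers.

\begin{theorem}\label{thm:blocks}
There is an isomorphism of $\Lambda$-algebras
\[
\Lambda[G]\cong\prod_{\ty}M_{d(\ty)}\big(\Lambda[H_\ty]\big),\qquad d(\ty)=[G:G_B]\,[N_J:N_I]^{1/2},
\]
where $\ty$ runs over representatives of the intertwining classes of types. The factors are the blocks of $\Lambda[G]$, and the resulting Morita equivalences are given by $\sigma\mapsto\pi(\ty,\sigma)$.
\end{theorem}

In particular, the same formula produces all of the irreducible representations of $G$ over any algebraically closed field of characteristic different from $p$. In these characteristics the decomposition matrix of $\GL_n(R)$ is a direct sum of decomposition matrices of products of general linear groups over finite fields.

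\begin{theorem}\label{thm:cuspidal}
For each type $\ty$, the extension $\kappa$ can be chosen so that the following holds for every $\sigma\in\Irr(H)$ and every frame $\ff$ in $A$. One has $\pres_\ff\pi(\ty,\sigma)\neq0$ if and only if some $G$-conjugate $\ff'$ of $\ff$ lies in $B$ and its image $\ol{\ff'}$ in $\ol B$ satisfies $\pres_{\ol{\ff'}}\sigma\neq0$. Consequently $\pi(\ty,\sigma)$ is cuspidal if and only if $\sigma$ is cuspidal with respect to the frames in $\ol B$.
\end{theorem}

\begin{corollary}\label{cor:cuspidal}
For every finite local ring $R$, the cuspidal representations of $\GL_n(R)$ are precisely the representations $\pi(\ty,\sigma)$ for which $\ol B$ is a single matrix algebra $M_m(\F_Q)$ and $\sigma$ is a cuspidal representation of $\GL_m(\F_Q)$ in the usual sense.
\end{corollary}

For the last result, let $\oo$ be the ring of integers in a finite extension of $\Q_p$, with uniformiser $\varpi$ and ramification index $e$. Let $R=\oo/\varpi^\ell$, $A=M_n(R)$ and $G=\GL_n(R)$, with $n\ge2$. For $X\in A$ let $C_X$ be the centraliser of $X$ in $A$. We define \emph{linkage} to be the equivalence relation on $A$ generated by similarity and by the relations $X\sim X+\varpi^{\ell-1}z$ for $z\in C_X$.

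\begin{theorem}\label{thm:matrices}
Suppose that $p>en^2+1$. Choose in each linkage class one matrix $X$ for which $|C_X|$ is as large as possible. Then $\Irr(G)$ is in bijection with the set of pairs $(X,\sigma)$, where $X$ is one of the chosen matrices and $\sigma\in\Irr(\ol{C_X}^{\,\times})$. The representation labelled by $(X,\sigma)$ has dimension
\[
\frac{[G:C_X^\times]}{[A:C_X]^{1/2}}\,\dim\sigma .
\]
It is cuspidal if and only if $X$ is similar to a direct sum of copies of one indecomposable matrix and $\sigma$ is cuspidal.
\end{theorem}

\begin{remarks*}\quad
\begin{enumerate}[$\square$]
\item The closest precedent for Theorem~\ref{thm:construction} is Halasi's proof \cite{Halasi1} of Gutkin's conjecture: if $K$ is a finite nilpotent $\F_q$-algebra, then every irreducible character of $1+K$ is induced from a linear character of the group attached to a subalgebra. See also \cite{Boyarchenko}. That theorem has been extended to split basic algebras \cite{Halasi2,AD} and to nilpotent algebras with involution \cite{Andre}; all of the groups concerned are solvable. The idea of descending through subalgebras is taken from these works.
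\item The expression $\theta(1+xy)\theta(1+yx)^{-1}$ comes from Vaserstein's work on $K_1$ \cite{Vaserstein}, and the identities that we use are forms of the Dennis--Stein relations \cite{DS}. The formula $\Ind(\kappa\otimes\sigma)$, the word `type', and the use of Sylow subgroups to find $\kappa$ follow \cite{BK,SS}. Our treatment of the involution follows \cite{Stevens}. Theorem~\ref{thm:blocks} may be compared with the reduction to depth zero of the $\Lambda$-blocks of tame $p$-adic groups \cite{DF}, and Theorem~\ref{thm:matrices} with Duflo's orbit method for algebraic Lie groups \cite{Duflo}.
\item The extension $\kappa$ is unique up to a twist by a linear character of $H$. In Theorem~\ref{thm:cuspidal} any choice will do, unless $H$ has a factor $\GL_2(\F_2)$ or $\Sp_2(\F_3)$.
\item On passing to finite quotients, Theorem~\ref{thm:construction} gives all of the smooth irreducible representations of $\GL_n(\oo)$, for every compact discrete valuation ring $\oo$, and more generally of the unit group of any $\oo$-order. We make no assertion about classical groups with $p=2$.
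\end{enumerate}
\end{remarks*}

\section{Proofs}

We begin with the facts that allow the two cases to be handled together. We write $X^\iota$ for the group of fixed points of $\iota$ in $X$.

\begin{lemma}\label{lem:coprime}
Let $X$ be a subquotient of $A^\times$ on which $\iota$ acts, and let $P$ be an $\iota$-stable $p$-subgroup of $X$.
\begin{enumerate}[\rm(a)]
\item Every $\iota$-stable coset of $P$ contains a fixed point. Thus if $P$ is normal, the map $X^\iota\to(X/P)^\iota$ is surjective.
\item An $\iota$-invariant linear character of $P$ is determined by its restriction to $P^\iota$. If $P$ is abelian, then every character of $P^\iota$ is such a restriction.
\item For each subring $B$, every frame in $\ol B$ lifts to a frame in $B$, and any two lifts are conjugate under $N_{J(B)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
In the linear case (a) and (b) are trivial, and (c) is the usual lifting of idempotents. In the classical case, (a) holds because an involution of a set of odd cardinality has a fixed point.

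If $\chi$ is an invariant character of $P$ then $\iota$ acts trivially on $P/\ker\chi$, so by (a) we have $\chi=1$ as soon as $\chi$ is trivial on $P^\iota$. If $P$ is abelian then it is the direct product of $P^\iota$ and the subgroup inverted by $\iota$. This gives (b).

For (c), consider all lifts of the given frame to sequences of orthogonal idempotents with sum $1$. These form a single orbit under $1+J(B)$, so their number is odd, and the involution $(f_i)\mapsto(f_{k+1-i}^*)$ fixes one of them. The elements of $1+J(B)$ conjugating one fixed lift to another form an $\iota$-stable coset, to which (a) applies.
\end{proof}

Let $\theta$ be an admissible character of $1+K$. Whenever $xy$ and $yx$ lie in $K$ we write
\[
\langle x,y\rangle=\theta(1+xy)\,\theta(1+yx)^{-1}=\langle y,x\rangle^{-1}.
\]
If $x''=x+x'+xyx'$, then $(1+xy)(1+x'y)=1+x''y$ and $(1+yx)(1+yx')=1+yx''$. Therefore
\begin{equation}\label{eq:DS}
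\langle x+x'+xyx',y\rangle=\langle x,y\rangle\langle x',y\rangle
\qquad\text{and}\qquad
\langle x,y+y'+yxy'\rangle=\langle x,y\rangle\langle x,y'\rangle
\end{equation}
whenever the right-hand sides are defined. In the classical case we have $\theta(h^*)=\theta(h)^{-1}$, and so $\langle x^*,y^*\rangle=\langle x,y\rangle$.

\begin{lemma}\label{lem:key}
Let $K$ be a nilpotent ideal of a subring $B$, and let $\theta$ be an admissible character of $1+K$. Then $Z=Z_B(K,\theta)$ is a subring containing $K$. The stabiliser of $\theta$ in $B^\times$ is $Z^\times$, and the stabiliser of $\theta|_{N_K}$ in $G_B$ is $G_Z$.
\end{lemma}

\begin{proof}
For $g\in B^\times$ we have $1+gy=g(1+yg)g^{-1}$, so $g$ lies in $Z$ if and only if it fixes $\theta$. In particular $1+K\subseteq Z$.

Fix $y\in K$ and put $\phi(b)=\langle b,y\rangle$ for $b\in B$. For $w\in K$, the first identity in \eqref{eq:DS} gives
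\[
\phi(w)=\phi(1)\phi(w)=\phi(1+w+yw)=1,
\]
so $K\subseteq Z$. The same identity now gives $\phi(b+(1+by)w)=\phi(b)$. As $1+by$ is a unit, $\phi$ is constant on the cosets of $K$. Since $byb'\in K$, a third application of the identity shows that $\phi(b+b')=\phi(b)\phi(b')$. Hence $Z$ is an additive subgroup of $B$. If $b,b'\in Z$ then
\[
\theta(1+bb'y)=\theta(1+b'yb)=\theta(1+ybb'),
\]
so $Z$ is closed under multiplication. In the classical case it is $*$-stable because $\langle b^*,y^*\rangle=\langle b,y\rangle$.

The ring $Z$ is finite, so $Z\cap B^\times=Z^\times$. Finally, the $G_B$-conjugates of $\theta$ are admissible, so they are determined by their restrictions to $N_K$, by Lemma~\ref{lem:coprime}(b).
\end{proof}

It follows that in any tower $(B,I,\theta)$ the set $I$ is a nilpotent ideal of $B$, the character $\theta$ is invariant under $B^\times$, and
\begin{equation}\label{eq:tracial}
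\theta(1+by)=\theta(1+yb)\qquad\text{for all }b\in B,\ y\in I.
\end{equation}

\begin{lemma}\label{lem:prolong}
Let $(B,I,\theta)$ be a tower, and let $K\supseteq I$ be a nilpotent ideal of $B$ such that $(1+K)/\ker\theta$ is abelian. Then every representation of $N_K$ that contains $\theta|_{N_I}$ contains $\theta'|_{N_K}$ for some admissible extension $\theta'$ of $\theta$ to $1+K$. In particular, such extensions exist.
\end{lemma}

\begin{proof}
Put $P=(1+K)/\ker\theta$. The group $N_K$ acts on the $\theta$-eigenspace of $N_I$ through its image in $P$, which is the abelian group $P^\iota$. Choose a character of $P^\iota$ occurring in this action. By Lemma~\ref{lem:coprime}(b) it comes from an admissible character $\theta'$ of $1+K$. This character agrees with $\theta$ on $N_I$, and hence on $1+I$.
\end{proof}

\begin{lemma}\label{lem:exhaustion}
Every irreducible representation $\pi$ of $G$ contains a type.
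\end{lemma}

\begin{proof}
The representation $\pi$ contains the tower $(A,0,1)$. Choose a tower $(B,I,\theta)$ contained in $\pi$ with $|I|$ maximal, and suppose that $\theta$ has an admissible extension to $1+K$ for a nilpotent ideal $K\supsetneq I$. After replacing $K$ by the last of the ideals $K^m+I$ that differs from $I$, we may assume that $K^2\subseteq I$. The commutators in $1+K$ then lie in $1+I$, and they are killed by the extension of $\theta$. So $(1+K)/\ker\theta$ is abelian, and Lemma~\ref{lem:prolong} gives a longer tower $(Z_B(K,\theta'),K,\theta')$ contained in $\pi$. This contradicts the choice of $I$.
\end{proof}

\textbf{From now until the end of the proof of Theorem~\ref{thm:cuspidal}, $\ty=(B,I,\theta)$ is a type.}

\begin{proposition}\label{prop:heisenberg}
We have $J^2\subseteq I$, and the formula $(g,h)\mapsto\theta(ghg^{-1}h^{-1})$ defines a nondegenerate alternating pairing on the abelian group $W=N_J/N_I$.
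\end{proposition}

\begin{proof}
Consider the ideal $S=\{y\in J\mid Jy+yJ\subseteq I\}$ of $B$. The symbol $\langle x,y\rangle$ is defined for $x\in J$ and $y\in S$, and \eqref{eq:tracial} gives
\begin{equation}\label{eq:balanced}
\langle xb,y\rangle=\langle x,by\rangle\qquad\text{and}\qquad\langle bx,y\rangle=\langle x,yb\rangle\qquad(b\in B).
\end{equation}
For $z\in I$, equations \eqref{eq:DS} and \eqref{eq:tracial} give $\langle x,y+(1+yx)z\rangle=\langle x,y\rangle$. So $\langle x,y\rangle$ depends only on $y$ modulo $I$.

We next identify the symbol with the commutator pairing. Put $g=1+x$, $y'=yg^{-1}$, $h=1+y'$ and $y''=y'h^{-1}=h^{-1}y'$. Then
\[
g(1+y)g^{-1}=h+xy'=(1+xy'')h\qquad\text{and}\qquad 1+y=h+y'x=h(1+y''x).
\]
The commutator of $1+x$ and $1+y$ is therefore $(1+xy'')\,h(1+y''x)^{-1}h^{-1}$, which lies in $1+I$. Since $\theta$ is invariant under $h$, and $y''\equiv y$ modulo $I$, we obtain
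\begin{equation}\label{eq:commutator}
\theta([1+x,1+y])=\langle x,y''\rangle=\langle x,y\rangle .
\end{equation}
The left-hand side is multiplicative in $1+x$ and in $1+y$, again because $\theta$ is invariant. As $S^2\subseteq I$, the group $(1+S)/(1+I)$ is the additive group $S/I$, and so the symbol is biadditive on $S$.

Let $K=\{y\in S\mid\langle x,y\rangle=1\text{ for all }x\in S\}$. This is an ideal of $B$ containing $I$, by \eqref{eq:balanced}; in the classical case it is $*$-stable because the symbol is $*$-invariant. By \eqref{eq:commutator} the group $(1+K)/\ker\theta$ is abelian. Lemma~\ref{lem:prolong} and the definition of a type now force $K=I$.

Suppose that $J^2\not\subseteq I$, and let $m\geq2$ be maximal with $J^m\not\subseteq I$. Then $J^m\subseteq S$. For $x_1\in J$, $x_2\in J^{m-1}$ and $y\in S$ we have $\langle x_1x_2,y\rangle=\langle x_1,x_2y\rangle=1$, because $x_2y\in I$. So $x_1x_2\in K=I$, which gives the contradiction $J^m\subseteq I$.

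Hence $J^2\subseteq I$ and $S=J$, and the commutator pairing on $(1+J)/(1+I)$ is nondegenerate. This finishes the proof in the linear case. In the classical case $(1+J)/(1+I)$ is the direct product of $W$ and the subgroup inverted by $\iota$. The two factors are orthogonal, since the pairing is $\iota$-invariant and $p$ is odd. So the pairing is nondegenerate on $W$.
\end{proof}

By the standard theory of finite Heisenberg groups, $N_J$ has a unique irreducible representation $\eta$ lying over $\theta|_{N_I}$, and
\begin{equation}\label{eq:eta}
\tr\eta(h)=\begin{cases}|W|^{1/2}\,\theta(h)&\text{if }h\in N_I,\\ 0&\text{otherwise.}\end{cases}
\end{equation}
In particular $\eta$ is invariant under $G_B$.

\begin{lemma}\label{lem:jacquet}
Let $U,L,V\subseteq G_B$ be the groups attached to a frame in $B$, and let $U_0$, $L_0$ and $V_0$ be their intersections with $N_J$. Then the space $\eta^{U_0}$ of $U_0$-fixed vectors is an irreducible representation of $L_0$, and $e_{U_0}e_{V_0}\eta\neq0$.
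\end{lemma}

\begin{proof}
If $x\in f_iIf_j$ with $i\neq j$, then $\theta(1+x)=\theta(1+f_ix)=\theta(1+xf_i)=1$. So $\theta$ is trivial on $U\cap N_I$ and on $V\cap N_I$.

The decomposition of $J/I$ into its upper triangular, diagonal and lower triangular parts is $\iota$-stable. By Lemma~\ref{lem:coprime}(a) it gives $W=W_+\times W_0\times W_-$, where the factors are the images of $U_0$, $L_0$ and $V_0$. Commutators of $L_0U_0$ with $U_0$ lie in $U\cap N_I$, so $W_+$ is orthogonal to $W_+\times W_0$. By nondegeneracy $|W_+|\le|W_-|$, and by symmetry equality holds. Thus $|W|^{1/2}=|W_+|\,|W_0|^{1/2}$.

For $l\in L_0$ and $u\in U_0$, the product $lu$ lies in $N_I$ only when both factors do. By \eqref{eq:eta}, the trace of $l$ on $\eta^{U_0}$ is therefore $|W_0|^{1/2}\theta(l)$ on the subgroup $L_0\cap N_I$, which has index $|W_0|$, and is zero elsewhere. This character has norm $1$. In the same way we find that the trace of $e_{U_0}e_{V_0}$ on $\eta$ is $|W|^{1/2}|W_+|^{-1}|W_-|^{-1}\neq0$.
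\end{proof}

\begin{proposition}\label{prop:extension}
The representation $\eta$ extends to $G_B$.
\end{proposition}

\begin{proof}
It is enough to extend $\eta$ to the preimage in $G_B$ of one Sylow subgroup of $H$ for each prime \cite[Corollary 11.31]{Isaacs}. For the primes other than $p$ this is automatic, since $N_J$ is a $p$-group \cite[Corollary 6.28]{Isaacs}.

There is a frame in $\ol B$ whose upper unipotent group is a Sylow $p$-subgroup of $H$. To obtain one, split a complete flag in each general linear factor, and a maximal flag of totally isotropic subspaces in each of the other factors. Lift this frame to $B$, and use the notation of Lemma~\ref{lem:jacquet}. By Lemma~\ref{lem:coprime}(a) the preimage of the Sylow subgroup is $UN_J$.

Extend the representation $\rho=\eta^{U_0}$ of $L_0$ to $UL_0$ by letting $U$ act trivially. Since $UL_0\cap N_J=U_0L_0$, the restriction of $\Ind_{UL_0}^{UN_J}\rho$ to $N_J$ is $\Ind_{U_0L_0}^{N_J}\rho$. This contains $\eta$ exactly once, by Frobenius reciprocity and Lemma~\ref{lem:jacquet}. As $\eta$ is invariant, that copy of $\eta$ is stable under $UN_J$, and it is the required extension.
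\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:construction} and \ref{thm:blocks}]
We have proved Theorem~\ref{thm:construction}(a). Put
\[
\varepsilon_i=|N_{I_i}|^{-1}\sum_{h\in N_{I_i}}\theta(h)^{-1}h\in\Lambda[G]\qquad\text{and}\qquad\varepsilon=\varepsilon_r,
\]
so that $\varepsilon=\varepsilon\varepsilon_i=\varepsilon_i\varepsilon$ for every $i$. The idempotent $\varepsilon$ commutes with $G_B$. If $g\in G$ does not lie in $B$, let $i$ be minimal with $g\notin B_i$. Then $g$ normalises $N_{I_i}$ and moves $\theta|_{N_{I_i}}$, by Lemma~\ref{lem:key}. So $\varepsilon_ig\varepsilon_i=0$, and hence $\varepsilon g\varepsilon=0$.

If $g_1,g_2,\dots$ are representatives for $G/G_B$, it follows that the elements $g_a\varepsilon g_b^{-1}$ are matrix units. The idempotent $E_\ty=\sum_ag_a\varepsilon g_a^{-1}$ is central, and
\[
\Lambda[G]E_\ty\cong M_{[G:G_B]}\big(\Lambda[G_B]\varepsilon\big).
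\]
The associated Morita equivalence is induction from $G_B$ to $G$.

Since $\Lambda$ is a B\'ezout domain with fraction field $\ol\Q$, we may realise $\kappa$ by matrices over $\Lambda$, of size $d=|W|^{1/2}$. The map $\eta:\Lambda[N_J]\varepsilon\to M_d(\Lambda)$ is an isomorphism: this is so over $\C$, and the inverse
\[
T\mapsto d\,|N_J|^{-1}\sum_{h\in N_J}\tr\big(T\eta(h)^{-1}\big)h
\]
is defined over $\Lambda$. The algebra homomorphism
\[
\Lambda[G_B]\varepsilon\to M_d(\Lambda)\otimes_\Lambda\Lambda[H],\qquad g\varepsilon\mapsto\kappa(g)\otimes\ol g,
\]
therefore maps each summand $\Lambda[gN_J]\varepsilon$ bijectively onto $M_d(\Lambda)\otimes\ol g$, so it is an isomorphism. We conclude that $\Lambda[G]E_\ty\cong M_{d(\ty)}(\Lambda[H])$, with Morita equivalence $\sigma\mapsto\pi(\ty,\sigma)$. An irreducible representation contains $\ty$ exactly when $E_\ty$ acts on it as the identity, so this proves Theorem~\ref{thm:construction}(b).

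Dat and Lanard \cite[Section 2]{DL} have shown that if $H^\circ$ is the group of rational points of a connected reductive group over a finite field of characteristic $p$, then $0$ and $1$ are the only central idempotents in $\Lambda[H^\circ]$. This applies to $H$ itself if there are no orthogonal factors. Otherwise $p$ is odd, and the theorem applies to a normal subgroup $H^\circ$ of $H$ whose index is a power of $2$. A central idempotent of $\Lambda[H]$ is then a sum of $2$-block idempotents. It is therefore supported on elements of odd order \cite[Chapter 3]{Navarro}, and so lies in $\Lambda[H^\circ]$. In all cases, then, $E_\ty$ is a primitive central idempotent of $\Lambda[G]$.

Consequently $E_\ty$ and $E_{\ty'}$ are either equal or orthogonal. They are equal if and only if $\varepsilon g\varepsilon'\neq0$ for some $g\in G$, which is to say that $\ty$ and $\ty'$ intertwine. The distinct $E_\ty$ have sum $1$, by Lemma~\ref{lem:exhaustion}. This proves Theorem~\ref{thm:construction}(c) and Theorem~\ref{thm:blocks}.
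\end{proof}

We turn to Theorem~\ref{thm:cuspidal}, starting with the choice of $\kappa$. A bar denotes the image in $\ol B$ or in $H$.

\begin{lemma}\label{lem:normalise}
The extension $\kappa$ can be chosen so that, for every frame in $B$, the group $U$ acts trivially on $\eta^{U_0}$.
\end{lemma}

\begin{proof}
Take any extension $\kappa$ and any frame $\ff$ in $B$. The group $LU$ preserves $\eta^{U_0}$. Since $[U,L_0]\subseteq U_0$, Lemma~\ref{lem:jacquet} and Schur's lemma show that $U$ acts on this space by a character $\phi_\ff$ of $\ol U$, and this character is invariant under $\ol L$. If $\ff$ is obtained from a frame $\ff'$ by adding together consecutive terms, then $U\subseteq U'$ and $0\neq\eta^{U_0'}\subseteq\eta^{U_0}$, so
\begin{equation}\label{eq:refine}
\phi_\ff=\phi_{\ff'}|_{\ol U}.
\end{equation}
Call a frame \emph{short} if it has three terms $(f_1,f_2,f_3)$, with $f_2=0$ in the linear case. The group $\ol U$ of any frame is generated by the corresponding groups of its short coarsenings. It is therefore enough to make $\phi_\ff$ trivial for every short frame $\ff$.

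Write $H=\prod_aH_a$, with one factor for each simple factor of $\ol B$, or for each pair of simple factors exchanged by $*$. The groups of a short frame decompose accordingly as $\ol U=\prod\ol U_a$ and $\ol L=\prod\ol L_a$. We claim that every $\ol L_a$-invariant character $\phi$ of $\ol U_a$ is trivial, unless $H_a$ is $\GL_2(\F_2)$ or $\Sp_2(\F_3)$.

If $H_a=\GL_m(\F_Q)$, then $\ol U_a$ is generated by blocks of $s\times t$ matrices. The group $\GL_s(\F_Q)\times\GL_t(\F_Q)$ fixes a nontrivial character of such a block only if $s=t=1$ and $Q=2$. This can happen only in the linear case, where $m=s+t$.

If $H_a$ is unitary, symplectic or orthogonal, let $s$ be the rank of $\ol{f_1}$ in this factor. The elements of $\ol U_a$ in $1+\ol{f_1}\,\ol B\,\ol{f_3}$ form a central subgroup $Y$, which is a space of hermitian, symmetric or alternating $s\times s$ matrices, respectively. The restriction $\phi|_Y$ corresponds to a form of the same kind that is invariant under the whole of $\GL_s$. In odd characteristic such a form vanishes, unless it is symmetric, $s=1$, and the field is $\F_3$. In that case $Y$ is the commutator subgroup of $\ol U_a$, unless $H_a=\Sp_2(\F_3)$. So apart from this exception $\phi$ is trivial on $Y$. The element $-\ol{f_1}+\ol{f_2}-\ol{f_3}$ of $\ol L$ inverts $\ol U_a/Y$, and so $\phi$ is trivial. This proves the claim.

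Now let $H_a$ be one of the two exceptional groups. Consider the frames $\ff_a=(c,1-c-c',c')$ in $B$ for which $\ol c$ and $\ol{c'}$ are idempotents of rank one in the simple factor belonging to $H_a$. These frames are all conjugate under $G_B$, by Lemma~\ref{lem:coprime}(c) and the $2$-transitivity of $H_a$ on the projective line. The group $\ol U$ of such a frame is a Sylow $p$-subgroup of $H_a$, and it maps isomorphically onto the abelianisation of $H_a$. After twisting $\kappa$ by a character of $H_a$, we may therefore assume that $\phi_{\ff_a}=1$ for all of these frames. We do this for every exceptional factor.

Finally, let $\ff$ be a short frame with $\ol U_a\neq1$ for an exceptional factor $H_a$. Lift the $a$-components of $\ol{f_1}$ and $\ol{f_3}$ to idempotents $c\in f_1Bf_1$ and $c'\in f_3Bf_3$, taking $c'=c^*$ in the classical case. The frame $(c,f_1-c,f_2,f_3-c',c')$ refines both $\ff$ and $\ff_a$. By \eqref{eq:refine}, the restriction of $\phi_\ff$ to $\ol U_a$ is $\phi_{\ff_a}=1$.
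\end{proof}

Let $\pi=\pi(\ty,\sigma)$ with $\sigma\in\Irr(H)$, and put $\pi_i=\varepsilon_i\pi$. By Lemma~\ref{lem:key} and Clifford's theorem, $\pi_i$ is an irreducible representation of $G_{B_i}$. We have $\pi_0=\pi$ and $\pi_r\cong\kappa\otimes\sigma$.

\begin{lemma}\label{lem:step}
Let $\ff$ be a frame in $B_{i-1}$. Then $\pres_\ff\pi_{i-1}\neq0$ if and only if some $G_{B_{i-1}}$-conjugate $\ff'$ of $\ff$ lies in $B_i$ and satisfies $\pres_{\ff'}\pi_i\neq0$.
\end{lemma}

\begin{proof}
Put $K=I_i$, let $U$ and $V$ be the groups attached to $\ff$ in $G_{B_{i-1}}$, and regard all idempotents as operators on $\pi_{i-1}$. The restriction of $\pi_{i-1}$ to $N_K$ is a sum of conjugates $\chi$ of $\theta$. The operator $e_{U\cap N_K}e_{V\cap N_K}$ is the sum of the projections onto the eigenspaces of those $\chi$ which are trivial on both $U\cap N_K$ and $V\cap N_K$.

Suppose that $e_Ue_V=e_Ue_{U\cap N_K}e_{V\cap N_K}e_V$ is nonzero. After conjugating $\ff$, we may assume that $\theta$ is trivial on $U\cap N_K$ and $V\cap N_K$, and that $e_U\varepsilon_ie_V\neq0$. By Lemma~\ref{lem:coprime}(b), $\theta$ is then trivial on $\wt U\cap(1+K)$ and $\wt V\cap(1+K)$. Let $f=f_1+\dots+f_j$ and $f'=1-f$. For $y\in K$ we have
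\[
1+fy=(1+fyf')(1+fyf)\qquad\text{and}\qquad 1+yf=(1+fyf)(1+f'yf),
\]
so $\theta(1+fy)=\theta(1+fyf)=\theta(1+yf)$. Thus $f\in B_i$ for every $j$, and $\ff$ lies in $B_i$. As $\varepsilon_i$ commutes with $G_{B_i}$, we have
\[
0\neq e_U\varepsilon_ie_V=e_U\big(e_{U\cap B_i}e_{V\cap B_i}\varepsilon_i\big)e_V,
\]
and therefore $\pres_\ff\pi_i\neq0$.

Conversely, suppose that $\ff$ lies in $B_i$ and that $\pres_\ff\pi_i\ne0$. Write $x_{jk}=f_jxf_k$. For $u\in U$ and $v\in V$ we have $(uv)_{jk}=\sum_{m\geq\max(j,k)}u_{jm}v_{mk}$. Descending induction on $\max(j,k)$ shows that if $uv\in B_i$, then $u$ and $v$ both lie in $B_i$. Since $\varepsilon_ig\varepsilon_i=0$ for $g\in G_{B_{i-1}}$ outside $B_i$, it follows that
\[
\varepsilon_ie_Ue_V\varepsilon_i=\frac{|U\cap B_i|\,|V\cap B_i|}{|U|\,|V|}\;e_{U\cap B_i}e_{V\cap B_i}\varepsilon_i\neq0.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cuspidal}]
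By Lemma~\ref{lem:step} and induction, $\pres_\ff\pi\neq0$ if and only if some $G$-conjugate $\ff'$ of $\ff$ lies in $B$ and satisfies $\pres_{\ff'}(\kappa\otimes\sigma)\neq0$. Choose $\kappa$ as in Lemma~\ref{lem:normalise}, and let $U,V\subseteq G_B$ be attached to $\ff'$. Then $e_U$ acts on $\kappa\otimes\sigma$ as $e_{U_0}\otimes e_{\ol U}$. The same applies to $V$, which is the group $U$ of the reversed frame. So $e_Ue_V$ acts as $e_{U_0}e_{V_0}\otimes e_{\ol U}e_{\ol V}$, and the first factor is nonzero by Lemma~\ref{lem:jacquet}. This proves the first assertion. The second follows because every frame in $\ol B$ lifts to $B$, and a frame in $B$ is proper if and only if its image is.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:cuspidal}]
If $\ol B$ is not simple, then it has a proper frame of central idempotents. For that frame $\ol U=\ol V=1$, so no $\sigma$ is cuspidal. If $\ol B=M_m(\F_Q)$, then by \cite[Theorem 2.4]{HL} we have $e_{\ol U}e_{\ol V}\sigma\neq0$ if and only if $\sigma^{\ol U}\neq0$, so the two notions of cuspidality for $\sigma$ agree. Now apply Theorems~\ref{thm:construction} and~\ref{thm:cuspidal}.
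\end{proof}

It remains to prove Theorem~\ref{thm:matrices}, whose notation and hypotheses we now adopt.

\begin{lemma}\label{lem:log}
Let $K$ be a nilpotent $R$-subalgebra (without identity) of $A$. The logarithm series induces a bijection $1+K\to K$. The linear characters of $1+K$ are the functions $\lambda\circ\log$, where $\lambda$ is an additive character of $K$ such that $\lambda(xy)=\lambda(yx)$ for all $x,y\in K$.
\end{lemma}

\begin{proof}
Let $\wt K$ be the preimage of $K$ in $M_n(\oo)$, and let $P$ be an ideal of this $\oo$-algebra. The left and right multiplications by $\wt K$ generate a nilpotent algebra of operators on $P/\varpi P$, which is a vector space of dimension at most $n^2$. So a product of $m$ elements of $\wt K$, one of which lies in $P$, belongs to $\varpi^{\lfloor(m-1)/n^2\rfloor}P$. On the other hand, the $\varpi$-adic valuation of $m!$ is at most $e(m-1)/(p-1)$. Taking $P=\wt K$, we see that $\exp$ and $\log$ are mutually inverse bijections between $\wt K$ and $1+\wt K$. Taking $P=\varpi^\ell M_n(\oo)$, we see that they descend to $K$ and $1+K$.

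We also have $\wt K^{p-1}\subseteq p\wt K$, because $p-2\geq en^2$. Thus $\wt K$ is a potent $\Z_p$-Lie lattice. For such a lattice, the orbit method of Gonz\'alez-S\'anchez \cite{GS1,GS2} asserts that the continuous irreducible characters of $\exp\wt K$ are the functions $|\Omega|^{-1/2}\sum_{\lambda\in\Omega}\lambda\circ\log$, where $\Omega$ runs over the orbits of $\exp\wt K$ on the continuous additive characters of $\wt K$. The linear characters correspond to the fixed points, and $\lambda$ is fixed by $1+x$ if and only if $\lambda(xy)=\lambda(yx)$ for all $y$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:matrices}]
Fix an additive character $\psi$ of $R$ that is nontrivial on $\varpi^{\ell-1}R$. The additive characters of $A$ are the functions $\lambda_X(y)=\psi(\tr Xy)$, for $X\in A$.

Let $\ty=(B,I,\theta)$ be a type. Every $B_i$ contains the centre $R$, so the $I_i$ are $R$-algebras, and Lemma~\ref{lem:log} allows us to write $\theta=\lambda\circ\log$. We have
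\begin{equation}\label{eq:additive}
B_i=\{b\in B_{i-1}\mid\lambda(by)=\lambda(yb)\text{ for all }y\in I_i\}.
\end{equation}
Indeed, both sides are subrings, they have the same units by Lemma~\ref{lem:key}, and a finite ring of odd order is additively generated by its units.

Put $\cA_\ty=\{X\in A\mid\lambda_X|_I=\lambda\}$. To each $p$-element $g\in G$ attach the function $X\mapsto\lambda_X(\log g)$, and extend this assignment linearly. It sends $\varepsilon$ to the characteristic function of $\cA_\ty$, and it sends $1$ to the constant function $1$. Applying it to the identity $\sum E_\ty=1$, we find that $A$ is the disjoint union of the sets $g\cA_\ty g^{-1}$, where $\ty$ runs over representatives of the intertwining classes and $g$ runs over $G/B^\times$. We shall show that for each $\ty$ the union of these sets is a single linkage class.

Let $X\in\cA_\ty$, and let $\perp$ refer to the pairing $\lambda_X(ab-ba)$ on $A$, whose radical is $C_X$. By \eqref{eq:additive} and induction we have $I^\perp=B$. Hence $C_X\subseteq B$ and $[I:I\cap C_X]=[A:B]$.

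We also have $J\cap J^\perp=I$. To see this, let $y\in J\cap J^\perp$, $x\in J$ and $b\in B$. Since $J^2\subseteq I$ we have
\[
\lambda(xby)=\lambda(yxb)=\lambda(byx)\qquad\text{and}\qquad\lambda(ybx)=\lambda(bxy)=\lambda(xyb).
\]
So $K=J\cap J^\perp$ is an ideal of $B$ containing $I$. By Lemma~\ref{lem:log} the function $\lambda_X\circ\log$ is a character of $1+K$ extending $\theta$, and so $K=I$. In particular $J\cap C_X=I\cap C_X$, and
\begin{equation}\label{eq:orbit}
[J:J\cap C_X]=[J:I]\,[A:B]\qquad\text{for every }X\in\cA_\ty .
\end{equation}

By the Wedderburn--Azumaya theorem \cite{Azumaya}, $B$ contains a separable $\Z_p$-subalgebra that maps onto $\ol B$. Let $\sum u_j\otimes v_j$ be a separability idempotent for this subalgebra, and put $X_0=\sum u_jXv_j$. Then $X_0$ commutes with the subalgebra. It lies in $\cA_\ty$, since for $y\in I$ we have
\[
\lambda_{X_0}(y)=\lambda\Big(\sum v_jyu_j\Big)=\lambda\Big(\sum u_jv_jy\Big)=\lambda(y).
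\]
In view of \eqref{eq:orbit}, the matrices $X\in\cA_\ty$ with $|C_X|$ maximal are therefore exactly those for which $C_X$ maps onto $\ol B$. For such a matrix we have $\ol{C_X}\cong\ol B$ and $[B^\times:C_X^\times]=[B:C_X]=[J:I][A:B]$, whence
\begin{equation}\label{eq:dimension}
[G:C_X^\times]\,[A:C_X]^{-1/2}=[G:B^\times]\,[J:I]^{1/2}=d(\ty).
\end{equation}

If $z\in B$ and $y\in J$, then $zy$ is nilpotent and so $\tr zy\in\varpi R$. Thus $X$ and $X+\varpi^{\ell-1}z$ define the same character of $J$. As $C_X\subseteq B$, this shows that the set of conjugates of elements of $\cA_\ty$ is a union of linkage classes.

To see that it is a single class, note that $|\cA_\ty|=[A:I]$. By \eqref{eq:orbit}, the group $1+J$ therefore has exactly $[B:J]$ orbits on $\cA_\ty$. For $z\in C_{X_0}$ put $X_z=X_0+\varpi^{\ell-1}z$, and suppose that $g\in1+J$ conjugates $X_z$ to $X_{z'}$. Then $g$ fixes $\lambda_{X_z}|_J$, so with respect to the pairing defined by $X_z$ we have $g-1\in J\cap J^\perp=I\subseteq B^\perp$. Hence $g$ fixes $\lambda_{X_z}|_B$, and it follows that $\tr((z-z')b)\in\varpi R$ for all $b\in B$. Since $p>n$, every element of the right ideal $(z-z')B$ is then nilpotent, and so $z-z'\in J$. As $C_{X_0}$ maps onto $\ol B$, the matrices $X_z$ meet all of the $[B:J]$ orbits. Every element of $\cA_\ty$ is thus linked to $X_0$.

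We have matched the intertwining classes of types with the linkage classes, in such a way that $\ol B\cong\ol{C_X}$ and \eqref{eq:dimension} holds for the chosen matrices. By the Krull--Schmidt theorem, $\ol{C_X}$ is simple if and only if $X$ is similar to a direct sum of copies of one indecomposable matrix. The theorem now follows from Theorem~\ref{thm:construction} and Corollary~\ref{cor:cuspidal}.
\end{proof}

\end{document}
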